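\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\def\d{\mathrm{d}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\W{\mathcal{W}}
\def\eps{\varepsilon}

\begin{document}

\title{Minimal graphs of linear height: a sharp threshold for volume growth\\ and area-minimizing examples in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Colding--Minicozzi showed that a proper minimal submanifold of sublinear height has Euclidean volume growth, and asked which linear height bounds have the same effect. We study this question for entire minimal graphs $u:\R^n\to\R^m$. We prove that a bound $|u|\le c|x'|+b$, where $x'$ consists of $k\geq2$ of the variables, forces Euclidean volume growth if $c<1/\sqrt{k-1}$. For $k<n$ and $m\ge2$ this is optimal: we construct graphs with $c=1/\sqrt{k-1}$ whose volume grows like $R^{n+1}$. For $k\geq7$ we calibrate these graphs by an explicit form. In particular, for every $n\ge8$ there is a non-affine entire area-minimizing graph $\R^n\to\R^2$ of linear growth, so the linear growth Liouville theorem for minimal hypersurfaces fails in codimension two even for minimizers.
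\end{abstract}

\tableofcontents

\section{Introduction}

A basic problem in the theory of minimal submanifolds is to decide when a bound on height gives a bound on volume, since the latter is what allows one to take tangent cones and apply the regularity theory. For entire graphs of codimension one the answer at linear height is as strong as possible. By the gradient estimate of Bombieri--De Giorgi--Miranda~\cite{BDM} and the theorem of Moser~\cite{Moser}, a solution of linear growth is affine. In arbitrary codimension, Colding--Minicozzi~\cite{CM1} proved that sublinear height implies Euclidean volume growth. In~\cite{CM2} they ask which linearly growing cones still force Euclidean growth. They find the borderline for holomorphic submanifolds, and they show that for general stationary integral varifolds no aperture is small enough.

Here we treat the question for entire graphs. Fix $2\le k\le n$, write $x=(x',x'')\in\R^k\times\R^{n-k}$, and consider the \emph{wedges}
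\begin{equation}\label{eq:wedge}
\W_k(c,b)=\{(x,w)\in\R^n\times\R^m: |w|\le c|x'|+b\}.
\end{equation}
The case $k=n$ is a round cone. We obtain three results.
\begin{itemize}
\item If $c<1/\sqrt{k-1}$, every entire minimal graph in $\W_k(c,b)$ has Euclidean volume growth (Theorem~\ref{thm:volume}).
\item If $k<n$ and $m\geq 2$, there is an entire minimal graph in some $\W_k(1/\sqrt{k-1},b)$ whose volume grows like $R^{n+1}$ (Theorem~\ref{thm:examples} and Corollary~\ref{cor:sharp}).
\item If moreover $k\ge7$, this graph is area-minimizing (Theorem~\ref{thm:minimizing}).
\end{itemize}
Table~\ref{table:thresholds} records the resulting \emph{critical aperture}, by which we mean the supremum of those $c$ for which $\W_k(c,b)$ forces Euclidean volume growth for all $b$.

\begin{table}[ht]
\centering
{\setlength{\extrarowheight}{4pt}
\begin{tabular}{|c|c|c|}
\hline
Entire graphs & Range & Critical aperture\\[2pt]
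\hline
minimal & $2\le k<n$ & $1/\sqrt{k-1}$\\[2pt]
\hline
area-minimizing & $7\le k<n$ & $1/\sqrt{k-1}$\\[2pt]
\hline
minimal & $3\le k=n$ & between $1/\sqrt{n-1}$ and $1/\sqrt{n-2}$\\[2pt]
\hline
area-minimizing & $8\le k=n$ & between $1/\sqrt{n-1}$ and $1/\sqrt{n-2}$\\[2pt]
\hline
\end{tabular}}
\caption{Critical apertures in any codimension $m\ge2$.}\label{table:thresholds}
\end{table}

The third result also answers a Liouville question. In codimension at least three, linear growth does not imply flatness, because of the Lawson--Osserman cone~\cite{LO}, which is calibrated~\cite{HL}, and the entire graphs asymptotic to it~\cite{DY}. These rest on the Hopf map, which has no counterpart in codimension two. There, holomorphic graphs of linear growth are affine, and to our knowledge no non-affine area-minimizing graph of linear growth was known. We obtain one over $\R^n$ for every $n\ge8$. After rescaling, it shows that smooth area-minimizing graphs of codimension two and bounded height satisfy no interior area bound and are not compact in $L^1$ (Corollary~\ref{cor:minimizing}).

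\begin{remark}
Two questions are left open. For round cones we locate the critical aperture only up to the factor $\sqrt{(n-1)/(n-2)}$. Also, our examples have unbounded gradient, so they do not decide whether an entire \emph{Lipschitz} minimal graph of codimension two must be affine.
\end{remark}

\textbf{Summary of results and organization of the paper.} In \S\ref{sec:prelim} we fix notation and recall how to use calibrations that are singular along subspaces.

The volume estimate is proved in \S\ref{sec:volume}. A graph can have large area only where its tangent planes nearly contain a vertical line. We construct a function that is subharmonic along all such planes and has compact support in the wedge.

In \S\ref{sec:screw} we impose a screw motion symmetry, which reduces the minimal surface system to an ordinary differential equation, and we find its asymptotics from a phase plane. Seen from far away, the resulting graph is a dense stack of parallel copies of the minimal cone over $S^{k-1}\times S^1$. This cone has aperture $1/\sqrt{k-1}$, which explains the threshold.

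In \S\ref{sec:calibration} we construct the calibration. Near the graph its squared norm is a cubic polynomial in one variable, with a double critical value along the graph, and the comass condition becomes an elementary inequality on a triangle in the phase plane.

\textbf{Links to related work.} Besides~\cite{CM1,CM2}, the closest result to Theorem~\ref{thm:volume} is Savin's regularity theorem~\cite{Savin}, which implies that entire minimal graphs are affine in cones of sufficiently small, unspecified aperture. Mass bounds for confined area-minimizing currents, a problem posed by Lin, are studied by Jiang--Xie~\cite{JX}. Testing stationarity with a convex function of a barrier is a standard device in maximum principles for varifolds; see White~\cite{White}.

The ansatz of \S\ref{sec:screw} is elementary and we claim no novelty for it. For $k=1$ it appears in Osserman's book~\cite{Osserman} and gives exponential growth. Related helicoidal submanifolds are due to Choe--Hoppe~\cite{CH} and Tsai--Tsui--Wan--Wang~\cite{TTWW1}. Our phase plane is the classical one for invariant minimal hypersurfaces~\cite{BDG,Lawson}, and in the limit of zero pitch our profile curve is that of a Hardt--Simon leaf~\cite{HS}. Mooney--Savin~\cite{MS} constructed singular local solutions in dimension three and codimension two by a different method.

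The calibration is in the spirit of Lawlor's~\cite{Lawlor}. Its two-term shape is close to that of the form used in~\cite{TTWW2} for higher-dimensional helicoids, which are hypersurfaces. Tsai--Wang~\cite{TW} calibrate all minimal graphs of codimension two whose $2$-dilation is at most one; the $2$-dilation of our examples is unbounded.

\section{Preliminaries}\label{sec:prelim}

This section collects the standard facts about minimal graphs and calibrations that are used later.

\subsection{Minimal graphs and vertical planes}

The graph of a $C^2$ map $u:\R^n\to\R^m$ is minimal if and only if
\begin{equation}\label{eq:mss}
\sum_{i,j} g^{ij}\partial_i\partial_ju=0,\qquad g_{ij}=\delta_{ij}+\partial_iu\cdot\partial_ju,
\end{equation}
and $C^2$ solutions are real analytic; see~\cite[\S2]{LO}. We say that an $n$-dimensional submanifold has \emph{Euclidean volume growth} if its volume in the ball of radius $R$ is $O(R^n)$. Inside a wedge we may replace the ball by the cylinder $\{|x|\le R\}$.

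\begin{dfn}
For an $n$-plane $T\subset\R^n\times\R^m$, let $J(T)\in[0,1]$ be the Jacobian of the projection $T\to\R^n$. We call $T$ \emph{vertical} if $J(T)=0$, that is, if $T$ contains a unit vector of $\{0\}\times\R^m$.
\end{dfn}

We write $\nabla_T$ for the component of the gradient in $T$, and $\tr_T$ for the trace of a quadratic form over $T$. If $V$ is a stationary $n$-varifold, for instance a properly immersed minimal submanifold, then
\begin{equation}\label{eq:stationary}
\int\tr_TD^2\Psi\,\d V=0
\end{equation}
for every $C^2$ function $\Psi$ whose support meets the support of $V$ in a compact set.

\subsection{Calibrations}

An oriented submanifold is \emph{area-minimizing} if each compact piece of it has least mass among compactly supported integral currents with the same boundary. We use the following version of the calibration argument of~\cite{HL}. Here $|\Omega|$ is the Euclidean norm, which dominates the comass.

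\begin{lem}\label{lem:calibration}
Let $Z\subset\R^N$ be a finite union of subspaces of codimension at least two. Let $\Omega$ be a continuous, weakly closed $n$-form on $\R^N\setminus Z$ with $|\Omega|\le1$. Let $M$ be a properly embedded oriented $n$-submanifold such that $M\cap Z$ has measure zero in $M$ and $\Omega$ restricts to the volume form of $M\setminus Z$. Then $M$ is area-minimizing.
\end{lem}

\begin{proof}
There are cutoff functions that vanish near $Z$, converge to $1$ off $Z$, and have gradients tending to zero in $L^1_{\mathrm{loc}}$. As $\Omega$ is bounded, it is therefore weakly closed on $\R^N$. Its mollifications $\Omega_j$ are smooth, exact, and satisfy $|\Omega_j|\le1$. If $S$ has the same boundary as a compact piece $M'$ of $M$, then $\int_{M'}\Omega_j=S(\Omega_j)$ is at most the mass of $S$. By dominated convergence, $\int_{M'}\Omega_j\to\Vol(M')$.
\end{proof}

\section{Volume growth below the critical aperture}\label{sec:volume}

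The aim of this section is to control the whole mass of a stationary varifold in a wedge by its projected mass. Throughout, $r=|x'|$.

\begin{thm}\label{thm:volume}
Let $2\le k\le n$ and $0<c<1/\sqrt{k-1}$. There are constants $\delta,\Lambda,C>0$, depending only on $n,m,k,c$, with the following properties.
\begin{itemize}
\item[\emph{(a)}] Every stationary $n$-varifold $V$ in $\R^{n+m}$ supported in $\W_k(c,\delta)$ satisfies
\[
\|V\|(\{|x|\le1\})\le C\int_{\{|x|\le\Lambda\}}J(T)\,\d V.
\]
\item[\emph{(b)}] Let $M\subset\W_k(c,b)$ be a properly immersed minimal $n$-submanifold that meets almost every plane $\{x\}\times\R^m$ at most $N$ times. Then $\Vol(M\cap\{|x|\le R\})\le CNR^n$ for all $R>b/\delta$.
\end{itemize}
In particular, entire minimal graphs in $\W_k(c,b)$ have Euclidean volume growth.
\end{thm}

\subsection{A barrier for vertical planes}

Fix $\sigma_1$ with $c^2<\sigma_1<1/(k-1)$, and put
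\[
\eta=\tfrac12(1-\sigma_1)\big(1-(k-1)\sigma_1\big)\in(0,\tfrac12).
\]
Because $\int^\infty\d r/r$ diverges, there is a smooth nondecreasing function $\sigma:[0,\infty)\to[0,\sigma_1]$ with $\sigma=0$ on $[0,1]$, with $\sigma=\sigma_1$ for large $r$, and with $r\sigma'\le\eta$ everywhere. Define
\[
\phi_0(x,w)=|w|^2-\int_0^r2\tau\sigma(\tau)\,\d\tau .
\]

\begin{lem}\label{lem:barrier}
At any point of $\W_k(c,0)$, every vertical plane $T$ with $\nabla_T\phi_0=0$ satisfies $\tr_TD^2\phi_0\ge2\eta$.
\end{lem}

\begin{proof}
Write vectors as $\xi=(\xi',\xi'',\xi_w)$ and let $B(\xi)=|\xi_w|^2-\sigma|\xi'|^2$, where $\sigma=\sigma(r)$. The form $\frac12D^2\phi_0$ is $B$ minus $r\sigma'$ times the square of the radial component of $\xi'$. Hence it suffices to prove that $\tr_TB\ge2\eta$.

Split $T=\R e\oplus T'$ orthogonally, where $e$ is a unit vector of $\{0\}\times\R^m$. Then $B(e)=1$. If $\sigma=0$, then $B\ge0$ and we are done. Otherwise $r>0$, and $T'$ is orthogonal to the nonzero vector $\nu=(-\sigma x',0,w)=\frac12\nabla\phi_0$. The eigenspaces of $B$ on $\nu^\perp$ are as follows.
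\begin{itemize}
\item The $k-1$ directions in $\R^k$ orthogonal to $x'$ have eigenvalue $-\sigma$.
\item The directions in $\R^{n-k}$ have eigenvalue $0$, and those in $\R^m$ orthogonal to $w$ have eigenvalue $1$.
\item If $w\neq0$, the remaining direction $(|w|x'/r,\,0,\,\sigma rw/|w|)$ has eigenvalue
\[
\lambda=\frac{\sigma^2r^2-\sigma|w|^2}{\sigma^2r^2+|w|^2}.
\]
\end{itemize}
If $\lambda<0$, then $r^2/|w|^2\ge c^{-2}>k-1$ gives
\[
\lambda\ge\sigma\big(\sigma r^2|w|^{-2}-1\big)\ge-\sigma\big(1-(k-1)\sigma\big).
\]
The trace of $B$ over $T'$ is at least the sum of its negative eigenvalues on $\nu^\perp$. Therefore
\[
\tr_TB\ge1-(k-1)\sigma-\sigma\big(1-(k-1)\sigma\big)=(1-\sigma)\big(1-(k-1)\sigma\big)\ge2\eta.\qedhere
\]
\end{proof}

\subsection{The mass estimate}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Since $\sigma_1>c^2$, the function $\phi_0$ tends to $-\infty$ uniformly on $\W_k(c,1)$ as $r\to\infty$. Choose $r_1\geq1$ such that $\phi_0\le-3$ on $\W_k(c,1)\cap\{r\ge r_1\}$, and let $K=2+\sup_{\W_k(c,1)}\phi_0$.

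The function $\phi_0$ does not depend on $x''$, and the set of $(x',w,T)$ with $r\le r_1$, $|w|\le cr$ and $J(T)=0$ is compact. By Lemma~\ref{lem:barrier} there is $A>0$ such that
\begin{equation}\label{eq:strict}
\tr_TD^2\phi_0+A|\nabla_T\phi_0|^2>\eta
\end{equation}
on this set. By continuity there is $\delta\in(0,1)$ such that~\eqref{eq:strict} holds whenever $r\le r_1$, $|w|\le cr+\delta$ and $J(T)\le\delta$.

For $\vartheta\in(0,1)$ put $\phi=\phi_0+2-\vartheta|x''|^2$ and $X=\W_k(c,\delta)\cap\{\phi\ge0\}$. On $X$ we have $r\le r_1$, $\vartheta|x''|^2\le K$ and $\phi\le K$. Thus $X$ is compact, and on $X$ the term $\vartheta|x''|^2$ has gradient $O(\sqrt\vartheta)$ and Hessian $O(\vartheta)$. We fix $\vartheta$ so small that
\[
\tr_TD^2\phi+A|\nabla_T\phi|^2\ge\eta/2\qquad\text{on $X$, whenever $J(T)\le\delta$.}
\]
Choose $\Lambda$ with $X\subset\{|x|\le\Lambda\}$, and note that $\phi\ge1$ where $|x|\le1$.

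Now take an integer $j\ge\max(3,1+AK)$ and let $\Psi=\max(\phi,0)^j$. At points of $X$ with $\phi>0$,
\[
\tr_TD^2\Psi=j\phi^{j-1}\Big(\tr_TD^2\phi+\frac{j-1}{\phi}|\nabla_T\phi|^2\Big)\ge j\phi^{j-1}\big(\tr_TD^2\phi+A|\nabla_T\phi|^2\big).
\]
The right-hand side is at least $\frac12j\eta\,\phi^{j-1}$ if $J(T)\le\delta$, and it is bounded below by a constant $-C_1$ for all $T$. Hence~\eqref{eq:stationary} gives
\[
\tfrac12j\eta\;V\big(\{|x|\le1,\ J\le\delta\}\big)\le C_1V\big(\{|x|\le\Lambda,\ J>\delta\}\big)\le\frac{C_1}{\delta}\int_{\{|x|\le\Lambda\}}J\,\d V .
\]
The measure of $\{|x|\le1,\ J>\delta\}$ is at most $\delta^{-1}$ times the same integral. This proves (a).

For (b), apply (a) to $R^{-1}M\subset\W_k(c,\delta)$. By the area formula, the integral of $J$ is at most $N$ times the volume of the ball of radius $\Lambda$ in $\R^n$.
\end{proof}

\section{Graphs at the critical aperture}\label{sec:screw}

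We now turn to examples. We work over $\R^k\times\R$ with coordinates $(x',t)$, identify $\R^2$ with $\C$, and set $\ell=k-1\ge1$.

\begin{thm}\label{thm:examples}
For every $k\ge2$ and every sufficiently small $\eps>0$ there is an entire solution of~\eqref{eq:mss} of the form
\begin{equation}\label{eq:ansatz}
u(x',t)=f(|x'|)\,e^{it/\eps},\qquad f(0)=1,
\end{equation}
whose graph $M_\eps\subset\R^{k+1}\times\C$ has the following properties.
\begin{itemize}
\item[\emph{(a)}] The profile satisfies $f(r)=r/\sqrt{k-1}+O(r^{-1/4})$ as $r\to\infty$.
\item[\emph{(b)}] The volume of $M_\eps$ in the ball of radius $R$ is comparable to $R^{k+2}$ for large $R$.
\end{itemize}
\end{thm}

\subsection{The profile equation}

We use the notation
\[
p=f',\qquad v=\sqrt{1+p^2},\qquad h=\sqrt{f^2+\eps^2},\qquad q=r/f .
\]
For a map of the form~\eqref{eq:ansatz}, the induced metric is $v^2\,\d r^2+r^2g_{S^\ell}+\eps^{-2}h^2\,\d t^2$. Thus~\eqref{eq:mss} is equivalent to
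\begin{equation}\label{eq:ode}
\frac{p'}{v^2}+\frac{\ell p}{r}=\frac{f}{h^2}.
\end{equation}
This equation also makes sense for $\eps=0$. Direct differentiation shows that it implies
\begin{equation}\label{eq:Pi}
\Pi'=\frac{r^\ell fv}{h}\quad\text{for}\quad\Pi=\frac{r^\ell hp}{v},\qquad\text{and}\qquad\Big(\frac{r^\ell h}{v}\Big)'=\ell r^{\ell-1}hv ,
\end{equation}
and that the first of these identities is equivalent to~\eqref{eq:ode}.

\begin{lem}\label{lem:existence}
For each $\eps\in[0,1]$, equation~\eqref{eq:ode} has a solution $f\in C^2[0,\infty)$ with $f(0)=1$ and $p(0)=0$. It satisfies $0<p\le r/\ell$ for $r>0$. The functions $f$ and $p/r$ are continuous in $(\eps,r)\in[0,1]\times[0,\infty)$, and $p/r=1/(k(1+\eps^2))$ at $r=0$.
\end{lem}

\begin{proof}
Write $p=r\gamma$ and $f=1+\int_0^rp$. Integrating the first identity in~\eqref{eq:Pi} turns the problem into
\[
\gamma=\frac{I}{\sqrt{1-r^2I^2}},\qquad I(r)=\frac1{h(r)}\int_0^1\tau^\ell\,\frac{fv}{h}(\tau r)\,\d\tau .
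\]
For small $r_0$, the right-hand side maps the unit ball of $C[0,r_0]$ to itself with Lipschitz constant $O(r_0^2)$, uniformly in $\eps$. This gives a local solution, depending continuously on $\eps$, with the stated value of $\gamma(0)$. It is $C^2$ up to $r=0$ by~\eqref{eq:ode}.

By~\eqref{eq:ode}, $p'>0$ wherever $p=0$ and $f>0$. So $p$ stays positive and $f\ge1$. Then $f/h^2\le1$, so $p'\le0$ wherever $p\ge r/\ell$. Thus $p\le r/\ell$, and the solution exists for all $r$.
\end{proof}

Let $\theta$ denote the argument of $w\in\C$, so that $t=\eps\theta$ locally on the graph, up to a constant. We shall need the weighted lengths
\begin{equation}\label{eq:P}
P_1(r)=\int_0^r\frac{\tau^\ell f^2v}{h}\,\d\tau,\qquad P_2(r)=\eps\int_0^r\frac{\tau^\ell v}{h}\,\d\tau ,
\end{equation}
which will be paired with $\d\theta$ and $\d t$ in \S\ref{sec:calibration}. They satisfy
\begin{equation}\label{eq:scaling}
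(\ell+2)P_1+(\ell+1)\eps P_2=\frac{r^\ell h\,(r+fp)}{v}.
\end{equation}
Indeed, both sides vanish at $r=0$, and by~\eqref{eq:Pi} both have derivative $(\ell+1)r^\ell hv+r^\ell f^2v/h$.

\subsection{Asymptotics}

Let a dot denote $r\,\d/\d r$. Equation~\eqref{eq:ode} becomes
\begin{equation}\label{eq:system}
\dot q=q(1-pq),\qquad\dot p=(1+p^2)(\mu q-\ell p),\qquad\mu=f^2/h^2 .
\end{equation}
Here $0\le1-\mu\le\eps^2/f^2\le\eps^2$. For $\eps=0$ the system is autonomous, and its only equilibrium with $p,q>0$ is $(p_*,q_*)=(\ell^{-1/2},\ell^{1/2})$.

\begin{lem}\label{lem:asymptotics}
For all sufficiently small $\eps\ge0$ we have $(p,q)=(p_*,q_*)+O(r^{-5/4})$ as $r\to\infty$. As $\eps\to0$, the functions $q$ and $z=\ell p/q$ converge uniformly on $[0,\infty)$ to their values for $\eps=0$.
\end{lem}

\begin{proof}
First let $\eps=0$. By~\eqref{eq:scaling},
\[
E:=\frac{(\ell+2)P_1}{(r^2+f^2)^{(\ell+2)/2}}=\frac{q^\ell(q+p)}{v\,(1+q^2)^{(\ell+2)/2}},\qquad\text{and so}\qquad\frac{\dot E}{E}=\frac{(\ell+2)\,q\,(1-pq)^2}{(q+p)(1+q^2)}\ge0 .
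\]
Since $E\le q^\ell(1+q^2)^{-(\ell+1)/2}$, for $r\geq1$ the function $q$ stays in a compact subinterval of $(0,\infty)$. So does $p$, because $\dot p$ has the sign of $q-\ell p$. The limit set of the trajectory is therefore a compact invariant subset of $\{pq=1\}$. On such a set $q$ and $p$ are constant in time, so the trajectory converges to $(p_*,q_*)$.

The linearization at $(p_*,q_*)$ has characteristic polynomial $\lambda^2+2\lambda+2+\ell(\lambda+2)$. Its real roots are less than $-2$, and its non-real roots have real part $-(\ell+2)/2\le-3/2$. Hence there is a Euclidean norm on $\R^2$ in which the distance $\varrho$ from $(p,q)$ to $(p_*,q_*)$ satisfies
\begin{equation}\label{eq:attract}
\dot\varrho\le-\tfrac54\varrho+C\eps^2f^{-2}
\end{equation}
along solutions of~\eqref{eq:system}, for all $\eps\in[0,1]$, as long as $\varrho$ is small.

Given a small $\varrho_0>0$, choose $r_0$ such that the solution with $\eps=0$ has $\varrho(r_0)<\varrho_0/2$. By Lemma~\ref{lem:existence} and~\eqref{eq:attract}, for all small $\eps$ we have $\varrho\le\varrho_0$ on $[r_0,\infty)$. On $[0,r_0]$, the functions $q=r/f$ and $z=\ell f\,p/r$ depend continuously on $\eps$ by Lemma~\ref{lem:existence}. This proves the uniform convergence. Finally, $f$ is comparable to $r$ for large $r$, so the last term in~\eqref{eq:attract} is $O(r^{-2})$. Integrating gives $\varrho=O(r^{-5/4})$.
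\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
By Lemma~\ref{lem:existence}, the map~\eqref{eq:ansatz} is a $C^2$ entire solution of~\eqref{eq:mss}. Part (a) follows from $f=r/q$ and Lemma~\ref{lem:asymptotics}. The volume of the graph over $\{r\le R,\ |t|\le R\}$ is
\[
2R\,|S^\ell|\,\eps^{-1}\int_0^Rr^\ell vh\,\d r .
\]
As $v$ is bounded and $h$ is comparable to $r$ at infinity, this is comparable to $R^{\ell+3}=R^{k+2}$, which gives (b).
\end{proof}

\subsection{Sharpness of the threshold}

\begin{cor}\label{cor:sharp}
\begin{itemize}
\item[]
\item[\emph{(a)}] Let $2\le k<n$ and $m\ge2$. For some $b$, the wedge $\W_k(1/\sqrt{k-1},b)$ contains an entire minimal graph with volume growth comparable to $R^{n+1}$.
\item[\emph{(b)}] All entire minimal graphs $\R^n\to\R^m$ of linear growth are affine if and only if $m=1$ or $n\le2$.
\end{itemize}
\end{cor}

\begin{proof}
For (a), take $M_\eps\times\R^{n-k-1}$ and include $\C$ in $\R^m$. This also proves the ``only if'' part of (b). The case $m=1$ of (b) follows from~\cite{BDM,Moser}, and $n=1$ is trivial. If $n=2$, a linear change of variables makes the coordinates isothermal~\cite[Theorem 5.1]{Osserman}. The components of $u$ are then harmonic, so they are affine if they have linear growth.
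\end{proof}

Since $\W_{n-1}(c,b)\subset\W_n(c,b)$, the case $k=n-1$ of (a) gives the upper bound for round cones in Table~\ref{table:thresholds}.

\section{The calibration}\label{sec:calibration}

In this last section we assume that $k\ge7$, so that $\ell\geq6$, and we abbreviate $L=\ell+2$. Our goal is the following.

\begin{thm}\label{thm:minimizing}
Let $k\ge7$. For all sufficiently small $\eps>0$ and all $d\ge0$, the graph $M_\eps\times\R^d$ is area-minimizing.
\end{thm}

Write $w=\rho e^{i\theta}$, and let $\omega$ be the pullback of the volume form of $S^\ell$ by $x'\mapsto x'/r$. For $C^1$ functions $U_1,U_2$ on the quadrant $\{r>0,\ \rho>0\}$, the form
\begin{equation}\label{eq:Omega}
\Omega=\omega\wedge(\d U_1\wedge\d\theta+\d U_2\wedge\d t)
\end{equation}
is continuous and weakly closed away from $Z=\{r=0\}\cup\{\rho=0\}$. Its norm is given by
\begin{equation}\label{eq:norm}
|\Omega|^2=r^{-2\ell}\big(\rho^{-2}|\nabla U_1|^2+|\nabla U_2|^2\big),
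\end{equation}
where $\nabla$ is the gradient in $(r,\rho)$. We shall choose $U_1,U_2$ so that Lemma~\ref{lem:calibration} applies.

\subsection{An invariant triangle}

We begin with two facts about the limiting case $\eps=0$. Put $s=q^2/\ell$, recall that $z=\ell p/q$, and define
\[
\Delta=\{(s,z):0\le s\le1,\ (2+s)/3\le z\le1\}.
\]

\begin{lem}\label{lem:triangle}
For $\eps=0$ we have $(s,z)\in\Delta$ for all $r\geq0$.
\end{lem}

\begin{proof}
In these variables~\eqref{eq:system} reads
\[
\dot s=2s(1-zs),\qquad\dot z=(\ell+z^2s)(1-z)-z(1-zs).
\]
At $r=0$ we have $s=0$ and $z=\ell/(\ell+1)\in(\frac23,1)$, so the trajectory is in the interior of $\Delta$ for small $r>0$. It cannot reach $s=0$ or the equilibrium $(1,1)$ at a finite positive $r$. On the edge $z=1$, $s<1$, we have $\dot z=s-1<0$. On the edge $3z=2+s$, $s<1$, we have $z\ge s$, and
\[
3\dot z-\dot s=(1-s)\Big(\ell+z^2s-2-\tfrac{11}{3}s-s^2\Big)\ge(1-s)\Big(4-\tfrac{11}3-(s^2-s^3)\Big)>0,
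\]
because $s^2-s^3\le\frac4{27}$. So the trajectory cannot leave $\Delta$.
\end{proof}

\begin{lem}\label{lem:F}
On $\Delta$ we have
\[
F(s,z):=L^2-8s(2-z)(\ell+z)-\tfrac5{12}\big(L-4sz(2-z)\big)^2\ \ge\ \tfrac43 .
\]
\end{lem}

\begin{proof}
Let $e=1-z$, so that $0\le e\le(1-s)/3$. Then $(2-z)(\ell+z)\le\ell+1+\ell e$, and so
\[
8s(2-z)(\ell+z)\le8(\ell+1)s+\tfrac83\ell(1-s).
\]
Next, $z(2-z)=1-e^2$ and $4se^2\le(1-s)/9$. Therefore
\[
0<L-4sz(2-z)\le s(\ell-2)+(1-s)\big(L+\tfrac19\big).
\]
By convexity of the square, and since $L^2-8(\ell+1)=(\ell-2)^2-8$,
\[
F\ge s\Big(\tfrac7{12}(\ell-2)^2-8\Big)+(1-s)\Big(L^2-\tfrac83\ell-\tfrac5{12}\big(L+\tfrac19\big)^2\Big).
\]
The first bracket is at least $\frac43$ because $\ell\ge6$. As $L\ge8$, the second is at least $L^2-\frac13L^2-\frac12L^2>\frac43$.
\end{proof}

\subsection{Polynomial potentials}

Now let $\eps>0$ be small. From here on, the constants in $O(\cdot)$ and the terms $o(1)$, as $\eps\to0$, are uniform in $r$. By Lemmas~\ref{lem:existence}, \ref{lem:asymptotics} and~\ref{lem:triangle}:
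\begin{itemize}
\item $f$ is uniformly comparable to $1+r$, $q$ is uniformly comparable to $\min(r,1)$, and $p=O(q)$;
\item $h/f=1+O(\eps^2)$;
\item $(s,z)$ lies within distance $o(1)$ of $\Delta$.
\end{itemize}
With $\Pi$ as in~\eqref{eq:Pi} and $P_1,P_2$ as in~\eqref{eq:P}, define
\[
Q_1=\frac{f^2\Pi}{h^2},\qquad Q_2=\frac{\eps\Pi}{h^2},\qquad a_1=2P_1-\tfrac12fQ_1,\qquad a_2=P_1-\tfrac12fQ_1 .
\]
In terms of the variable $y=\rho^2/f(r)^2$, set
\begin{equation}\label{eq:potentials}
\tilde U_1=a_1y-a_2y^2,\qquad\tilde U_2=P_2+\tfrac12fQ_2\,(y-1).
\end{equation}
Along the profile curve $y=1$ we have $\tilde U_i=P_i$ and $\partial_\rho\tilde U_i=Q_i$, and hence $\partial_r\tilde U_i=P_i'-pQ_i$. If $\mathbf t=(1,p)/v$ is the unit tangent of the curve, this says that
\begin{equation}\label{eq:jet}
\nabla\tilde U_1=\frac{r^\ell f^2}{h}\,\mathbf t,\qquad\nabla\tilde U_2=\frac{r^\ell\eps}{h}\,\mathbf t\qquad\text{on }y=1 .
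\end{equation}

The second potential is small. We have $P_2=O(\eps r^\ell q)$, $P_2'=O(\eps r^\ell)$ and $fQ_2=O(\eps r^\ell)$. By~\eqref{eq:Pi},
\[
(fQ_2)'=\eps(f/h^2)'\,\Pi+\eps(f/h^2)\,\Pi'=O(\eps r^\ell).
\]
Since $\nabla y$ is bounded for $y\le2$, it follows that
\begin{equation}\label{eq:U2}
|\tilde U_2|+|\nabla\tilde U_2|=O(\eps r^\ell)\qquad\text{for }0\le y\le2 .
\end{equation}

For the first potential, the identity~\eqref{eq:scaling} and the bound on $P_2$ give
\[
\frac{P_1}{r^\ell f^2}=\frac{q+p}{Lv}+O(\eps^2q),\qquad\frac{fQ_1}{r^\ell f^2}=\frac pv+O(\eps^2q).
\]
Therefore
\begin{equation}\label{eq:a}
\frac{a_1}{r^\ell f^2}=\frac{4q-(\ell-2)p}{2Lv}+O(\eps^2q),\qquad\frac{a_2}{r^\ell f^2}=\frac{2q-\ell p}{2Lv}+O(\eps^2q).
\end{equation}
Also $fQ_1=(f^3/h^2)\Pi$ and $(f^3/h^2)'=p(1+O(\eps^2))$. So by~\eqref{eq:Pi},
\begin{equation}\label{eq:a2prime}
\frac{a_2'}{r^\ell f}=v-\frac12\Big(\frac{p^2}{v}+v\Big)+O(\eps^2)=\frac1{2v}+O(\eps^2).
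\end{equation}
Since $2q-\ell p=q(2-z)$, we have $a_2>0$. Thus, for fixed $r$, the function $\tilde U_1$ attains its maximum at
\[
y_*(r)=\frac{a_1}{2a_2}=\frac{4-z+2z/\ell}{2(2-z)}+O(\eps^2).
\]
The fraction on the right increases with $z$, and $\ell\geq6$. Hence
\begin{equation}\label{eq:ystar}
\tfrac54-o(1)\le y_*\le\tfrac53+o(1).
\end{equation}

\subsection{The norm estimate}

Let $G(r,y)$ be the right-hand side of~\eqref{eq:norm} with $\tilde U_1,\tilde U_2$ in place of $U_1,U_2$.

\begin{lem}\label{lem:G}
There is $\kappa>0$ such that, for all small $\eps$, we have $G\le1-\kappa(y-1)^2$ whenever $0\le y\le y_*(r)$.
\end{lem}

\begin{proof}
Write $\tilde U_1=\alpha\rho^2-\beta\rho^4$, where $\alpha=a_1/f^2$ and $\beta=a_2/f^4$. Then
\[
\rho^{-2}|\nabla\tilde U_1|^2=\rho^2(\alpha'-\beta'\rho^2)^2+4(\alpha-2\beta\rho^2)^2 .
\]
As $\tilde U_2$ is affine in $\rho^2$, the function $|\nabla\tilde U_2|^2$ is quadratic in $\rho^2$. So for fixed $r$, $G$ is a polynomial in $y$ of degree at most three.

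By~\eqref{eq:jet}, $G=1$ at $y=1$. Along the profile curve, $\mathbf t\cdot\nabla(\partial_\rho\tilde U_i)=Q_i'/v$. Using~\eqref{eq:jet} again, together with $Q_1+\eps Q_2=\Pi$ and~\eqref{eq:Pi}, we find at $y=1$ that
\[
\partial_\rho G=\frac{2(Q_1'+\eps Q_2')}{r^\ell hv}-\frac{2f}{h^2}=0 .
\]
Consequently
\begin{equation}\label{eq:factor}
G=1+(y-1)^2(n_0+n_1y),\qquad n_0=G(r,0)-1,\qquad n_1=\big(f^3\beta'/r^\ell\big)^2 .
\end{equation}

It remains to compute $n_0$ and $n_1$. By~\eqref{eq:U2} and~\eqref{eq:a},
\[
n_0=\frac{(4q-(\ell-2)p)^2-L^2(1+p^2)}{L^2v^2}+O(\eps^2)=\frac{8(2q-\ell p)(q+p)-L^2}{L^2v^2}+O(\eps^2).
\]
By~\eqref{eq:a} and~\eqref{eq:a2prime},
\[
\frac{f^3\beta'}{r^\ell}=\frac{a_2'}{r^\ell f}-\frac{4p\,a_2}{r^\ell f^2}=\frac{L-4p(2q-\ell p)}{2Lv}+O(\eps^2).
\]
Now $(2q-\ell p)(q+p)=s(2-z)(\ell+z)$ and $p(2q-\ell p)=sz(2-z)$. Hence
\[
n_0+\tfrac53n_1=-\frac{F(s,z)}{L^2v^2}+O(\eps^2).
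\]
By Lemma~\ref{lem:F} we have $F(s,z)\ge\frac43-o(1)$. The functions $v$ and $n_1\geq0$ are uniformly bounded, and $y_*\le\frac53+o(1)$. So $n_0+n_1y\le-\kappa$ on $[0,y_*]$ for some fixed $\kappa>0$ and all small $\eps$. The claim follows from~\eqref{eq:factor}.
\end{proof}

\subsection{Area-minimizing graphs of linear growth}

\begin{proof}[Proof of Theorem~\ref{thm:minimizing}]
Take $\eps$ small enough that $y_*>\frac65$, as~\eqref{eq:ystar} allows. Fix a smooth function $\chi(y)$ equal to $1$ for $y\le\frac65$ and to $0$ for $y\ge2$. Define
\[
U_1=\begin{cases}\tilde U_1,&y\le y_*(r),\\ a_1^2/(4a_2),&y\ge y_*(r),\end{cases}\qquad\qquad U_2=\chi(y)\,\tilde U_2 .
\]
Since $\partial_\rho\tilde U_1=0$ at $y=y_*$, the function $U_1$ is $C^1$. For $y\ge y_*$, its gradient equals that of $\tilde U_1$ at the point with the same $r$ and with $y=y_*$.

We check that the form~\eqref{eq:Omega} satisfies $|\Omega|\le1$. If $y\le\frac65$, then $|\Omega|^2=G\le1$ by Lemma~\ref{lem:G}. If $\frac65\le y\le y_*$, the same lemma gives
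\[
r^{-2\ell}\rho^{-2}|\nabla U_1|^2\le G\le1-\kappa/25 .
\]
The bound by $1-\kappa/25$ persists for $y\ge y_*$, since there $\nabla U_1$ is independent of $\rho$ and $\rho^{-2}$ decreases. By~\eqref{eq:U2}, $r^{-2\ell}|\nabla U_2|^2=O(\eps^2)$ everywhere. So $|\Omega|\le1$ once $\eps$ is small.

On $M_\eps$ we have $y=1$ and $\d t=\eps\,\d\theta$. By~\eqref{eq:jet}, the restriction of $\Omega$ to $M_\eps\setminus Z$ is
\[
r^\ell\omega\wedge v\,\d r\wedge\frac{f^2\,\d\theta+\eps\,\d t}{h}=r^\ell\omega\wedge v\,\d r\wedge\frac h\eps\,\d t .
\]
This is the volume form for one of the two orientations of $M_\eps$. The set $M_\eps\cap Z$ is the helix $\{r=0\}$, which has measure zero in $M_\eps$. Lemma~\ref{lem:calibration}, applied to the wedge product of $\Omega$ with the volume form of $\R^d$, finishes the proof.
\end{proof}

Together with Theorem~\ref{thm:volume} and Corollary~\ref{cor:sharp}, this establishes the remaining rows of Table~\ref{table:thresholds}. We end with the consequences announced in the introduction.

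\begin{cor}\label{cor:minimizing}
Let $n\ge8$.
\begin{itemize}
\item[\emph{(a)}] There is a non-affine real analytic map $u:\R^n\to\R^2$ with $|u(x)|\le|x|/\sqrt{n-2}+b$ whose graph is area-minimizing and has volume growth comparable to $R^{n+1}$.
\item[\emph{(b)}] There are real analytic maps $u_j:\R^n\to\R^2$ with area-minimizing graphs such that $\sup_{B_1}|u_j|\to1/\sqrt{n-2}$, the area of the graph over $B_{1/2}$ tends to infinity, and no subsequence converges in $L^1(B_{1/2})$.
\end{itemize}
\end{cor}

\begin{proof}
For (a), take $k=n-1$ in Theorems~\ref{thm:examples} and~\ref{thm:minimizing}. For (b), let $u_j(x)=u(jx)/j$. The area over $B_{1/2}$ is comparable to $j$. The functions $|u_j|$ converge uniformly to $|x'|/\sqrt{n-2}$, while $u_j\to0$ weakly because of the factor $e^{ijt/\eps}$. This rules out convergence in $L^1$.
\end{proof}

\begin{remark}
The restriction $k\ge7$ is the natural one for this method. In the limit $\eps\to0$ the construction calibrates a hypersurface of $\R^{k+2}$ asymptotic to the cone over $S^{k-1}\times S^1$, and this cone is area-minimizing only when $k\ge7$; see~\cite{Lawlor}.
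\end{remark}

\end{document}
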